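# Sharp dimension-free stability of the entropy power inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the deficit in the Shannon–Stam entropy power inequality with weight $\lambda$ is at least $c\lambda(1-\lambda)$ times the squared Hellinger distance to the equality cases. The constant $c$ is absolute, and only finiteness of the entropies is assumed. The exponent and the dependence on $\lambda$ are optimal. The same method gives sharp dimension-free stability of the Blaschke–Santaló inequality, without any symmetry assumption.

## 1. Results

For a random vector $X$ in $\mathbb R^n$ with density $f$, let $h(X)=-\int f\log f$. For independent $X,Y$ of finite entropy and $0<\lambda<1$, the entropy power inequality (EPI) states that
$$\delta_\lambda(X,Y):=h(\sqrt\lambda X+\sqrt{1-\lambda}\,Y)-\lambda h(X)-(1-\lambda)h(Y)\ge0 .$$
Equality holds exactly for Gaussians with a common covariance. The stability problem asks how close $X,Y$ must be to such a pair when the deficit is small.

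Let $\gamma_{m,\Sigma}$ be the Gaussian density with mean $m$ and covariance $\Sigma\succ0$. Put $\gamma_t=\gamma_{0,tI}$ and $\gamma=\gamma_1$. The Hellinger distance $H(f,g)=\|\sqrt f-\sqrt g\|_2$ satisfies $H^2\le\|f-g\|_1\le2H$. Set
$$d(f)=\inf_{m,\Sigma}H(f,\gamma_{m,\Sigma}).$$
We identify laws with their densities. The letters $c,C$ denote positive absolute constants, which may change from line to line.

**Theorem 1.** *For every $n\ge1$, every $\lambda\in(0,1)$, and all independent $X\sim f$, $Y\sim g$ in $\mathbb R^n$ with finite entropies,*
$$\delta_\lambda(X,Y)\ \ge\ c\,\lambda(1-\lambda)\inf_{m,m',\Sigma}\Big[H^2(f,\gamma_{m,\Sigma})+H^2(g,\gamma_{m',\Sigma})\Big].$$
*In particular, the same bound holds with the $L^1$ distance in place of $H$.*

To see that this is sharp, take $X\sim N(0,e^{2s})$ and $Y\sim N(0,1)$ with $|s|\le1$. The deficit is $\frac12\log(\lambda e^{2s}+1-\lambda)-\lambda s\le C\lambda(1-\lambda)s^2$, while the infimum is at least $cs^2$.

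**Previous results.** Carlen and Soffer [9] proved qualitative stability under moment assumptions. Quantitative estimates were obtained under spectral gap or log-concavity hypotheses, notably by Ball–Barthe–Naor [2], Ball–Nguyen [3], Courtade–Fathi–Pananjady [13] and Eldan–Mikulincer [15]. In general, stability fails in relative entropy and in the Wasserstein distance $W_2$ [13].

The best result I know without extra hypotheses is due to El Fartass, Gavalakis and Kontoyiannis [16, Theorem 1.4]. They show that, in a fixed dimension, $\delta_{1/2}\to0$ forces the $L^1$ distance to the equality cases to tend to zero. Their theorem gives no rate. Theorem 1 gives the optimal rate, uniformly in the dimension, for every weight.

Our second result concerns the volume product. For a probability density $f$, put
$$f^\circ(y)=\inf_x\frac{e^{-\langle x,y\rangle}}{f(x)},\qquad M(f)=\inf_z\int\big(f(\cdot-z)\big)^\circ .$$

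**Theorem 2.** *Every probability density on $\mathbb R^n$ satisfies $M(f)\le(2\pi)^n\big(1-c\,d(f)^2\big)$. Every convex body $K\subset\mathbb R^n$ satisfies*
$$\min_z|K|\,|(K-z)^\circ|\le|B_2^n|^2\big(1-c\,A(K)^2\big),\qquad A(K):=\inf_{E\text{ ellipsoid}}\frac{|K\triangle E|}{|K|}.$$

Böröczky, Patsalos and Saroglou [6] proved the second bound for symmetric bodies, with a constant depending on $n$, and showed that the exponent $2$ is optimal. The functional estimate of Barthe, Böröczky and Fradelizi [4] has an exponent that deteriorates with $n$.

**Method.** Nakamura and Tsuji [18] study the volume product by passing to a Brascamp–Lieb type integral for even functions and proving its monotonicity under heat flow. Our argument for the EPI has a similar structure.

For even laws, the EPI deficit dominates the deficit of a Brascamp–Lieb integral. Heat-flow monotonicity then reduces stability to a small neighbourhood of the Gaussians, where the Hermite expansion gives a dimension-free spectral gap. Conditioning removes the evenness assumption, and two further entropy inequalities give the sharp dependence on $\lambda$. Theorem 2 uses the Nakamura–Tsuji monotonicity theorem itself, as extended in [11].

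The use of a flow to pass from local to global stability follows [14]. The splitting of a perturbation into small and large parts follows Christ [10]. Stability of Young's inequality and Rioul's transport argument are also ingredients of [16].

## 2. Tools

Let $\mathcal P$ be the class of laws with finite entropy and finite second moment. It is closed under products and surjective linear maps, and almost all conditional laws given a projection belong to it.

**Brascamp–Lieb** [5, 8]. Let $P_i$ be orthogonal projections and $c_i>0$, with $\sum c_iP_i=I$. Then, for $f_i\ge0$,
$$\int\prod f_i(P_iz)^{c_i}dz\le\prod\Big(\int f_i\Big)^{c_i}.\tag{1}$$
If $Z$ has law in $\mathcal P$ and $f_i$ is the density of $P_iZ$, Jensen's inequality gives the entropic form (due to Carlen and Cordero-Erausquin)
$$\sum c_ih(P_iZ)-h(Z)\ \ge\ -\log\int\prod f_i(P_iz)^{c_i}dz\ \ge\ 0.\tag{2}$$
If only $\sum c_iP_i\preceq I$ and $Z$ is standard Gaussian, completing the decomposition of $I$ in (1) gives
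$$\mathbb E\prod|F_i(P_iZ)|\le\prod\|F_i\|_{L^{1/c_i}(\gamma)}.\tag{3}$$

**Hermite expansion and hypercontractivity.** Let $\Pi_k$ be the projection of $L^2(\gamma)$ onto the Hermite polynomials of degree $k$. Let $\xi,\xi'$ be jointly Gaussian standard vectors with cross-covariance $\rho I$. Then $\mathbb E\,u(\xi)v(\xi')=\sum_k\rho^k\langle\Pi_ku,\Pi_kv\rangle$. Nelson's theorem gives, with norms taken with respect to $\gamma$,
$$\mathbb E|u(\xi)v(\xi')|\le\|u\|_p\|v\|_q\ \text{ if }p,q>1,\ (p-1)(q-1)\ge\rho^2;\qquad\|\Pi_{\le2}u\|_2\le3\|u\|_{4/3}.\tag{4}$$

**Lemma 3 (local to global).** *Let $\mathcal E$ and $D\ge0$ be functionals of a tuple $\mathbf f$ of probability densities. Suppose that:*

- *$\mathcal E(\mathbf f*\gamma_t)\le\mathcal E(\mathbf f)$ for all $t>0$;*
- *$D$ is Lipschitz for the Hellinger distance and vanishes at each $(\gamma_t,\dots,\gamma_t)$;*
- *$\mathcal E\ge\kappa D^2$ whenever $D\le\varepsilon_0$, for some $\kappa,\varepsilon_0>0$.*

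*Then $\mathcal E\ge\kappa\min(D,\varepsilon_0)^2$ for all tuples.*

*Proof.* The function $t\mapsto D(\mathbf f*\gamma_t)$ is continuous on $[0,\infty)$. It tends to $0$ at infinity, because
$$\|f*\gamma_t-\gamma_t\|_1\le\int f(y)\,\|\gamma_t(\cdot-y)-\gamma_t\|_1\,dy\to0.$$
If $D(\mathbf f)>\varepsilon_0$, choose $t$ with $D(\mathbf f*\gamma_t)=\varepsilon_0$. Then $\mathcal E(\mathbf f)\ge\mathcal E(\mathbf f*\gamma_t)\ge\kappa\varepsilon_0^2$. ∎

## 3. A dimension-free Brascamp–Lieb estimate

For $\mu\in[\frac13,\frac12]$, define
$$e_1=(1,0),\quad e_2=(0,1),\quad e_{3,4}=(\sqrt\mu,\pm\sqrt{1-\mu}),\qquad(c_1,\dots,c_4)=(1-\mu,\mu,\tfrac12,\tfrac12).$$
Then $\sum c_i\,e_i\otimes e_i=I$, $\sum c_i=2$ and $c_i\in[\frac13,\frac23]$. The numbers $\rho_{ij}=\langle e_i,e_j\rangle$ satisfy $\rho_{ij}^2\le\frac23$, and hence $|\rho_{ij}|\le\frac56$, for $i\ne j$.

For $z=(x,y)\in\mathbb R^{2n}$ let $L_iz=e_{i1}x+e_{i2}y$. For four probability densities on $\mathbb R^n$, set
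$$\Lambda_\mu(\mathbf f)=\int_{\mathbb R^{2n}}\prod_if_i(L_iz)^{c_i}dz,\qquad D_\mu(\mathbf f)^2=\inf_{z,\Sigma}\sum_ic_iH^2(f_i,\gamma_{L_iz,\Sigma}).$$

**Proposition 4.** *We have $1-\Lambda_\mu(\mathbf f)\ge c\,D_\mu(\mathbf f)^2$, with $c$ independent of $n$ and $\mu$.*

For stability with a fixed Brascamp–Lieb datum, see [1, 10]. Related dimension-free estimates for bosonic states appear in [7]. We need uniformity in $n$ and $\mu$, so we give a full proof.

*Proof.* **Step 1: monotonicity** (as in [5, 8]). Let $F=\prod(f_i\circ L_i)^{c_i}$. The heat kernel of $\mathbb R^{2n}$ equals $\prod(\gamma_t\circ L_i)^{c_i}$. By (1), its convolution with $F$ is pointwise at most $\prod((f_i*\gamma_t)\circ L_i)^{c_i}$. Integration gives $\Lambda_\mu(\mathbf f)\le\Lambda_\mu(\mathbf f*\gamma_t)$.

Since $D_\mu\le2$, Lemma 3 lets us assume that $\varepsilon=D_\mu(\mathbf f)$ is below a small absolute constant.

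**Step 2: normalization.** When $(m,\Sigma)$ leaves every compact subset of the parameter space, $\sqrt{\gamma_{m,\Sigma}}$ tends weakly to $0$ in $L^2$, so $H^2(f_i,\gamma_{m,\Sigma})\to2$. Thus the infimum defining $D_\mu$ is attained if $\varepsilon^2<\frac23$.

Both $\Lambda_\mu$ and $D_\mu$ are unchanged when each $f_i$ is pushed forward by $x\mapsto Ax+L_iz_0$, with $A$ invertible. We may therefore assume that the minimizer is $(z,\Sigma)=(0,I)$.

In the rest of this proof, norms and expectations are Gaussian. For a quadruple $v=(v_i)$ write
$$|v|^2=\sum c_i\|v_i\|_2^2,\qquad R(v)=\mathbb E\Big(\sum c_i\,v_i\circ L_i\Big)^2=\sum_k\sum_{i,j}c_ic_j\rho_{ij}^k\langle\Pi_kv_i,\Pi_kv_j\rangle.$$
Put $u_i=\sqrt{f_i/\gamma}-1$, so that $|u|=\varepsilon$. The conditions $\int f_i=1$, stationarity in $z$, and stationarity in $\Sigma$ give, respectively,
$$\Pi_0u_i=-\tfrac12\|u_i\|_2^2,\qquad\sum c_i(\Pi_1u_i)\circ L_i=0,\qquad\sum c_i\Pi_2u_i=0.\tag{5}$$

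**Step 3: the spectral gap.** We have $\sum_jc_j\rho_{ij}^2=1$. For $k\ge3$, it follows that
$$\sum_jc_j|\rho_{ij}|^k\le c_i+\tfrac56(1-c_i)\le\tfrac{17}{18}.$$
Hence $R(\Pi_kv)\le\frac{17}{18}|\Pi_kv|^2$ for every $v$ and $k\ge3$.

The symmetric matrix $(\sqrt{c_ic_j}\,\rho_{ij}^2)$ has trace $2$ and rank at most $3$. It has the eigenvector $(\sqrt{c_i})_i$ with eigenvalue $1$, and the eigenvector $(0,0,1,-1)$ with eigenvalue $2\mu(1-\mu)$. Its other eigenvalues are therefore $0$ and $1-2\mu(1-\mu)\le\frac59$. With (5), this gives
$$R(\Pi_{\le2}u)\le\tfrac59|\Pi_{\le2}u|^2+C\varepsilon^4.$$

Let $\tau\in(0,\frac12)$, to be chosen later. Split $u_i=s_i+\ell_i$, where $s_i=u_i1_{\{|u_i|\le\tau\}}$. By (4), Hölder's inequality and Chebyshev's inequality,
$$\|\Pi_{\le2}\ell_i\|_2\le3\|u_i\|_2\,\gamma\{|u_i|>\tau\}^{1/4}\le C_\tau\varepsilon^{3/2}.$$
Combining these estimates,
$$R(s)\le\tfrac{17}{18}|s|^2+C_\tau\varepsilon^{5/2}.\tag{6}$$

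**Step 4: expansion.** Write $(1+u_i)^{2c_i}-1=\alpha_i+\beta_i$, with $\alpha_i$ supported on $\{|u_i|\le\tau\}$ and $\beta_i$ on the complement. Then
$$|\alpha_i|\le\min(1,C\tau),\qquad|\alpha_i-2c_is_i|\le C\tau|s_i|,\qquad|\beta_i|^p\le C_\tau u_i^2\quad(1\le p\le1/c_i).$$
We expand $\Lambda_\mu=\mathbb E\prod_i(1+\alpha_i+\beta_i)\circ L_i$. Besides the constant $1$, there are five kinds of terms.

*(i) One factor.* For $r\ge0$ and $0<a<1$,
$$1-a+ar-r^a\ge\min(a,1-a)(\sqrt r-1)^2.$$
For $a\le\frac12$ this is the AM–GM inequality $1-2a+2a\sqrt r\ge r^a$. For $a\ge\frac12$ it is $(2a-1)r+2(1-a)\sqrt r\ge r^a$. At $r=(1+u)^2$, the left side equals $2a(1-a)u^2+O(|u|^3)$. Since $\mathbb E(1+u_i)^2=1$, we obtain
$$-\mathbb E(\alpha_i+\beta_i)\ge2c_i(1-c_i)\|s_i\|_2^2+\tfrac13\|\ell_i\|_2^2-C\tau\varepsilon^2.$$

*(ii) Two $\alpha$'s and no $\beta$.* These terms sum to $2R(s)-2\sum c_i^2\|s_i\|_2^2+O(\tau\varepsilon^2)$.

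*(iii) At least three $\alpha$'s and no $\beta$.* By Cauchy–Schwarz, these are $O(\tau\varepsilon^2)$.

*(iv) Exactly one $\beta_i$ and at least one $\alpha_j$.* By (4), such a term has absolute value at most
$$\|\beta_i\|_{3/2}\|\alpha_j\|_{7/3}\le C_\tau\varepsilon^{4/3+6/7}\le C_\tau\varepsilon^{2+1/9}.$$

*(v) At least two $\beta$'s.* Let $B$ be their index set, and let $1\ge\theta_1\ge\theta_2$ be the eigenvalues of $\sum_{i\in B}c_ie_i\otimes e_i$. Keeping only two summands shows that $\theta_2\ge\frac13(1-\frac56)=\frac1{18}$. The weights $\tilde c_i=c_i/\theta_1\in[c_i,1]$ are admissible in (3), and $\sum_B\tilde c_i\ge1+\frac1{18}$. The term therefore has absolute value at most
$$\prod_{i\in B}\|\beta_i\|_{1/\tilde c_i}\le C_\tau\varepsilon^{2+1/9}.$$

Adding these bounds and using (6),
$$1-\Lambda_\mu\ge2\big(|s|^2-R(s)\big)+\tfrac13|\ell|^2-C\tau\varepsilon^2-C_\tau\varepsilon^{2+1/9}\ge\big(\tfrac19-C\tau-C_\tau\varepsilon^{1/9}\big)\varepsilon^2.$$
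Choose $\tau$ small, and then the bound on $\varepsilon$ small. Neither choice depends on $n$ or $\mu$. ∎

## 4. Balanced weights

**Proposition 5.** *If $\mu\in[\frac13,\frac12]$ and $f,g\in\mathcal P$, then $d(f)^2+d(g)^2\le C\delta_\mu(f,g)$.*

*Proof.* Let $X\sim f$ and $Y\sim g$ be independent. Put $S=\sqrt\mu X+\sqrt{1-\mu}\,Y$, with density $f_S$.

**Even laws.** Suppose first that $f$ and $g$ are even. Then $L_3(X,Y)$ and $L_4(X,Y)$ both have density $f_S$. The left side of (2), for $Z=(X,Y)$, is
$$(1-\mu)h(X)+\mu h(Y)+h(S)-h(X)-h(Y)=\delta_\mu(f,g).$$
Hence $1-\Lambda_\mu(f,g,f_S,f_S)\le\delta_\mu(f,g)$. By Proposition 4, for every $\eta>C\sqrt{\delta_\mu(f,g)}$ there are $m,m',\Sigma$ with $H(f,\gamma_{m,\Sigma})\le\eta$ and $H(g,\gamma_{m',\Sigma})\le\eta$.

Since $f$ is even,
$$H(\gamma_{m,\Sigma},\gamma_{0,\Sigma})\le H(\gamma_{m,\Sigma},\gamma_{-m,\Sigma})\le2\eta.$$
The same holds for $m'$, so $H(f,g)\le6\eta$. We have proved
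$$H^2(f,g)\le C\delta_\mu(f,g)\qquad\text{for even }f,g\in\mathcal P.\tag{7}$$

**General laws.** We use the doubling device of Lieb and of Geng–Nair [17]. Take two independent copies $(X_1,Y_1),(X_2,Y_2)$ of $(X,Y)$. Put $X_\pm=(X_1\pm X_2)/\sqrt2$, and define $Y_\pm$ and $S_\pm$ similarly.

Let $p_x$ be the density of $X_-$ given $X_+=x$, and $q_y$ that of $Y_-$ given $Y_+=y$. Exchanging the two copies shows that these densities are even. We have
$$2h(S)=h(S_+)+h(S_-\mid S_+)\ge h(S_+)+h(S_-\mid X_+,Y_+).$$
Also $2h(X)=h(X_+)+h(X_-\mid X_+)$, and likewise for $Y$. Therefore, by the EPI and (7),
$$2\delta_\mu(f,g)\ge\delta_\mu(X_+,Y_+)+\mathbb E\,\delta_\mu(p_{X_+},q_{Y_+})\ge c\,\mathbb EH^2(p_{X_+},q_{Y_+}).$$
Since $X_+$ and $Y_+$ are independent, some fixed $y$ satisfies $\mathbb EH^2(p_{X_+},q_y)\le C\delta_\mu(f,g)$. If $f_+$ is the density of $X_+$, a rotation of coordinates gives
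$$\Lambda_{1/2}(f,f,f_+,q_y)=\iint f_+(x)\sqrt{p_x(u)q_y(u)}\,du\,dx=1-\tfrac12\mathbb EH^2(p_{X_+},q_y).$$
A second application of Proposition 4 gives $d(f)^2\le C\delta_\mu(f,g)$. The argument for $g$ is identical. ∎

## 5. Changing the weight

The next lemma raises a small weight to a balanced one while leaving either variable untouched. Its two inequalities are analogues of the Ruzsa and Plünnecke inequalities that are exact for Gaussians. Compare Courtade [12] for a related inequality with a Gaussian summand.

Fix $k\ge2$, and put $N=1+(k-1)\lambda$ and $\mu=k\lambda/N$. Let $e=k^{-1/2}(1,\dots,1)\in\mathbb R^k$, and let $Q$ be the projection onto $e^\perp$. Matrices on $\mathbb R^k$ act on $\mathbb R^k\otimes\mathbb R^n$ through the first factor.

Let $\mathbf X=(X_1,\dots,X_k)$ and $\mathbf Y=(Y_1,\dots,Y_k)$ consist of copies of $X$ and $Y$. All these copies, together with $X$ and $Y$, are independent. Put $\bar X=k^{-1/2}\sum X_j$ and $\bar Y=k^{-1/2}\sum Y_j$.

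**Lemma 6.** *If the laws of $X,Y$ lie in $\mathcal P$, then*
$$\text{(a)}\quad\mathbb E\,\delta_\mu\big(X,\operatorname{Law}(\bar Y\mid Q\mathbf Y)\big)\le\frac\mu\lambda\,\delta_\lambda(X,Y),\qquad\text{(b)}\quad\delta_\mu(\bar X,Y)\le\frac\mu\lambda\,\delta_\lambda(X,Y).$$

*Proof.* Write $S=\sqrt\lambda X+\sqrt{1-\lambda}\,Y$. Let $b_1,\dots,b_k$ be the standard basis of $\mathbb R^k$. The vectors
$$v_j=\sqrt{N/k}\,e+\sqrt{1-\lambda}\,Qb_j$$
have length one, and $\sum v_j\otimes v_j=N\,e\otimes e+(1-\lambda)Q$. Since $1-\mu=(1-\lambda)/N$, it follows that
$$\frac1N\sum_jv_j\otimes v_j+\mu Q=I,\qquad\sum_j(I-v_j\otimes v_j)+k\lambda\,e\otimes e=(k-1+\lambda)I.\tag{8}$$

(a) Let $Z=e\otimes(\sqrt\mu X+\sqrt{1-\mu}\,\bar Y)+Q\mathbf Y$. Its coordinate along $v_j$ is $\sqrt\lambda X+\sqrt{1-\lambda}\,Y_j$. By (2) and the first identity in (8),
$$h(Z)\le\tfrac kNh(S)+\mu h(Q\mathbf Y).$$
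The left side of (a) equals
$$h(Z)-h(Q\mathbf Y)-\mu h(X)-(1-\mu)\big(kh(Y)-h(Q\mathbf Y)\big).$$
This is at most $\frac kNh(S)-\mu h(X)-(1-\mu)kh(Y)=\frac kN\delta_\lambda(X,Y)$, and $k/N=\mu/\lambda$.

(b) Now let
$$W=\sqrt\mu\,\bar X+\sqrt{1-\mu}\,Y,\qquad Z=e\otimes(\sqrt{1-\mu}\,\bar X-\sqrt\mu\,Y)+Q\mathbf X.$$
The pair $(W,Z)$ is an orthogonal image of $(\mathbf X,Y)$. The coordinate of $Z$ along $v_j$ is $\sqrt{1-\lambda}\,X_j-\sqrt\lambda\,Y$. Deleting this coordinate from $(W,Z)$ leaves an orthogonal image of
$$\big((X_i)_{i\ne j},\ \sqrt\lambda X_j+\sqrt{1-\lambda}\,Y\big).$$
Similarly, $W$ and the coordinate of $Z$ along $e$ form an orthogonal image of $(\bar X,Y)$.

Apply (2), with the second identity in (8), to the law of $Z$ given $W$, and average. We obtain
$$(k-1+\lambda)\big[kh(X)+h(Y)-h(W)\big]\le k\big[(k-1)h(X)+h(S)-h(W)\big]+k\lambda\big[h(\bar X)+h(Y)-h(W)\big].$$
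This rearranges to $Nh(W)-k\lambda h(\bar X)-(1-\lambda)h(Y)\le k\delta_\lambda(X,Y)$, which is (b). ∎

For $\lambda\le\frac12$, choose $k=\lfloor(1-\lambda)/\lambda\rfloor$. Then $\mu/(1-\mu)=k\lambda/(1-\lambda)\in(\frac12,1]$, so $\mu\in(\frac13,\frac12]$. Apply Proposition 5 in (a) to control $X$, and in (b) to control $Y$. If $k=1$, apply it directly. This gives
$$d(f)^2+d(g)^2\le C\,\delta_\lambda(f,g)/\lambda\qquad(f,g\in\mathcal P,\ \lambda\le\tfrac12).\tag{9}$$

## 6. Matching the covariances

It remains to show that the two Gaussians in (9) can be given the same covariance. Let $\psi(s)=\min(s^2,1)$, and note that $\sqrt\psi$ is subadditive.

**Lemma 7.** *Let $\lambda\le\frac12$, let $f,g\in\mathcal P$ be positive continuous densities on $\mathbb R$, and let $\sigma>0$. Then*
$$\psi(\log\sigma)\le C\big[\delta_\lambda(f,g)/\lambda+H^2(f,\gamma_{\sigma^2})+H^2(g,\gamma)\big].$$

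*Proof.* Let $F,G$ be the increasing $C^1$ maps transporting $\gamma$ to $f,g$. We start with Rioul's argument [20]. For independent standard normals $U,V$, put
$$\xi=\sqrt\lambda\,U+\sqrt{1-\lambda}\,V,\qquad\zeta=\sqrt{1-\lambda}\,U-\sqrt\lambda\,V.$$
These are again independent standard normals. Conditioning on $V$ and changing variables in $U$ gives
$$h\big(\sqrt\lambda F(\xi)+\sqrt{1-\lambda}\,G(\zeta)\big)\ge h(\gamma)+\mathbb E\log\big(\lambda F'(\xi)+(1-\lambda)G'(\zeta)\big).$$
Also $h(f)=h(\gamma)+\mathbb E\log F'(\xi)$, and similarly for $g$. These logarithms are integrable because $F'=\gamma/(f\circ F)$ and $G'=\gamma/(g\circ G)$. With $s=\log(F'(\xi)/G'(\zeta))$, we get
$$\delta_\lambda(f,g)\ge\mathbb E\big[\log(\lambda e^s+1-\lambda)-\lambda s\big]\ge2\lambda\,\mathbb E\log\cosh(s/2)\ge c\lambda\,\mathbb E\psi(s).\tag{10}$$
The middle step uses concavity in $\lambda$.

Next let $\varepsilon=H(g,\gamma)$. We claim that
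$$\mathbb E\big[\psi(\log G'(\zeta))\,1_{\{|\zeta|\le1\}}\big]\le C\varepsilon^2.\tag{11}$$
We may assume $\varepsilon\le\frac1{10}$. The distribution functions of $g$ and $\gamma$ differ by at most $\varepsilon$, so $|G(x)-x|\le C\varepsilon$ for $|x|\le1$. Write
$$\log G'(x)=\log\frac{\gamma(x)}{\gamma(G(x))}+\log\frac\gamma g(G(x)).$$
The first term is $O(\varepsilon)$ on $[-1,1]$. For the second, the bound $\psi(\log t)\le C(\sqrt t-1)^2$ gives $\int g\,\psi(\log(\gamma/g))\le C\varepsilon^2$. This proves (11).

By scaling, (11) also holds for $F'/\sigma$, with $\varepsilon=H(f,\gamma_{\sigma^2})$. Finally,
$$\psi(\log\sigma)\le3\big[\psi(s)+\psi(\log(F'(\xi)/\sigma))+\psi(\log G'(\zeta))\big].$$
Integrate over the event $\{|\xi|\le1,\ |\zeta|\le1\}$ and use (10) and (11). ∎

### Proof of Theorem 1

By symmetry we assume $\lambda\le\frac12$. We may also assume that the deficit is finite.

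**Approximation.** Condition $X$ on $\{|x|\le R,\ f(x)\le R\}$, and $Y$ on the analogous set, obtaining $X_R$ and $Y_R$. As $R\to\infty$, these converge to $X,Y$ in Hellinger distance and in entropy.

The law of $S=\sqrt\lambda X+\sqrt{1-\lambda}\,Y$ is a mixture of four laws, according to which of the two conditions hold. Use concavity of entropy. In the three exceptional components, use
$$h(\sqrt\lambda X'+\sqrt{1-\lambda}\,Y')\ge h(X')+\tfrac n2\log\lambda.$$
Their weighted contribution is at least $-o(1)$, because $f\log f$ is integrable. Hence $\limsup_R\delta_\lambda(X_R,Y_R)\le\delta_\lambda(X,Y)$.

For bounded, compactly supported densities, dominated convergence gives $\delta_\lambda(f*\gamma_t,g*\gamma_t)\to\delta_\lambda(f,g)$ as $t\to0$. The right side of Theorem 1 is continuous for the Hellinger distance. We may therefore assume that $f$ and $g$ are Gaussian convolutions of compactly supported laws.

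**Normalization.** Fix $\eta>\delta_\lambda(f,g)/\lambda$. By (9), there are Gaussians $\Gamma,\Gamma'$ with
$$H^2(f,\Gamma)\le C_1\eta,\qquad H^2(g,\Gamma')\le C_1\eta.$$
We must bound the infimum in Theorem 1 by $C\eta$. Since $H^2\le2$, we may assume $C_1\eta\le\frac1{32}$.

The problem is invariant under separate translations and a common invertible linear map. So we may take $\Gamma=\bigotimes_i\gamma_{\sigma_i^2}$ and $\Gamma'=\gamma$. Since $H^2$ is subadditive over products, $H^2(\Gamma,\gamma)\le C\sum_i\psi(\log\sigma_i)$. By the triangle inequality, it suffices to prove
$$\sum_i\psi(\log\sigma_i)\le C\eta.\tag{12}$$

**Conditioning on coordinates.** Let $f_i^x$ be the density of the $i$th coordinate of $X$, given that the preceding coordinates are $x_1,\dots,x_{i-1}$. Define $g_i^y$ in the same way. These densities satisfy the hypotheses of Lemma 7. Put
$$\Delta(x,y)=\sum_i\delta_\lambda(f_i^x,g_i^y),\qquad a(x)=\sum_iH^2(f_i^x,\gamma_{\sigma_i^2}),\qquad b(y)=\sum_iH^2(g_i^y,\gamma).$$
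The chain rule and the inequality $h(S_i\mid S_{<i})\ge h(S_i\mid X_{<i},Y_{<i})$ give $\mathbb E\Delta(X,Y)\le\lambda\eta$. Since $\Delta\ge0$, we get $\mathbb P(\Delta(X,Y)>4\lambda\eta)\le\frac14$.

To control $a$, integrate successively in $x_n,\dots,x_1$ to obtain
$$\int\sqrt{f\Gamma}\ \prod_i\Big(1-\tfrac12H^2(f_i^x,\gamma_{\sigma_i^2})\Big)^{-1}dx=1.$$
The product is at least $1+a/2$, so $\int a\sqrt{f\Gamma}\le H^2(f,\Gamma)$. The set $\{f>4\Gamma\}$ has $f$-measure at most $4H^2(f,\Gamma)$. Outside this set, $f\le2\sqrt{f\Gamma}$. Therefore
$$\mathbb P\big(a(X)>16C_1\eta\big)\le4C_1\eta+\tfrac18\le\tfrac14.$$
The same bound holds for $b(Y)$.

Some pair $(x,y)$ thus satisfies $\Delta(x,y)\le4\lambda\eta$ and $a(x),b(y)\le16C_1\eta$. Apply Lemma 7 to each pair $(f_i^x,g_i^y)$ and sum over $i$. This gives (12). Letting $\eta\downarrow\delta_\lambda(f,g)/\lambda$ completes the proof. ∎

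## 7. Proof of Theorem 2

Nakamura and Tsuji [18, Theorem 1.2] proved that $M(f)\le M(f*\gamma_t)$ for even $f$. Their Fokker–Planck flow differs from the heat flow only by a dilation and a time change. Cordero-Erausquin, Fradelizi and Langharst [11, Corollary 1.6] extended this inequality to all $f$. By Lemma 3, it suffices to treat the case where $\varepsilon=d(f)$ is below a small absolute constant.

Both $M$ and $d$ are affine invariant. As in Section 3, we may assume that a closest Gaussian is $\gamma$. Then $w=\sqrt{f/\gamma}-1$ satisfies
$$\|w\|_2=\varepsilon,\qquad\Pi_0w=-\varepsilon^2/2,\qquad\Pi_1w=\Pi_2w=0.$$
Norms and expectations below are Gaussian, and all error terms are uniform in $n$. Put
$$u=\log(f/\gamma),\qquad v(y)=\inf_x\big[\tfrac12|x-y|^2-u(x)\big].$$
Then $\mathbb Ee^u=1$ and $f^\circ=(2\pi)^ne^v\gamma$. It suffices to show that $\mathbb Ee^v\le1-c\varepsilon^2$.

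**The bounded parts.** Let $\tau=0.01$, and let $p,q$ be the truncations of $u,v$ to $[-\tau,\tau]$. Truncation is odd, nondecreasing and $1$-Lipschitz, so
$$p(x)+q(y)\le\tfrac12|x-y|^2.\tag{13}$$
We have $|p|\le4|w|$ and $|p-2w|\le C|w|^{3/2}$. Hence $\mathbb Ep^2\le16\varepsilon^2$ and, by (4), $\|\Pi_{\le2}p\|_2^2\le C\varepsilon^3$.

We use a standard consequence of the Benamou–Brenier formula, applied along the linear interpolation (see [19]). If $\mathbb E\varphi=0$ and $|\varphi|\le\kappa<1$, then
$$W_2^2\big((1+\varphi)\gamma,\gamma\big)\le\frac1{1-\kappa}\sum_{k\ge1}\frac{\|\Pi_k\varphi\|_2^2}k.$$
Take $\varphi=3(p-\mathbb Ep)$ and integrate (13) against an optimal coupling. This gives
$$\mathbb E(p+q)\le\Big(-3+\frac3{2(1-6\tau)}\Big)\mathbb Ep^2+C\varepsilon^3\le-1.4\,\mathbb Ep^2+C\varepsilon^3.$$
Taking $x=y$ in (13) gives $-2\tau\le p+q\le0$, and so $\mathbb E(p+q)\le-50\,\mathbb E(p+q)^2$.

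Average these two bounds with weights $0.8$ and $0.2$, and use $q^2\le1.1p^2+11(p+q)^2$. We obtain
$$\mathbb E(p+q)\le-0.52\,\mathbb E(p^2+q^2)+C\varepsilon^3.$$
Since $e^s\le1+s+0.51s^2$ for $|s|\le\tau$,
$$\mathbb Ee^p+\mathbb Ee^q-2\le-0.01\,\mathbb E(p^2+q^2)+C\varepsilon^3.\tag{14}$$

**The upper tails.** Let $T(u)=\mathbb E(e^u-e^\tau)_+$, and define $T(v)$ similarly. Put $\beta=\gamma\{v\le-\tau\}\le\mathbb Eq^2/\tau^2$. Suppose $\beta<\frac12$, and write $\beta=\Phi(-L)$, where $\Phi$ is the standard normal distribution function and $L\in(0,\infty]$.

The sets $\{u>\tau+s^2/2\}$ and $\{v>-\tau\}$ are at distance at least $s$. The Gaussian isoperimetric inequality therefore gives
$$\gamma\{u>\tau+s^2/2\}\le\Phi(-L-s)\le\beta e^{-Ls-s^2/2}.$$
Consequently,
$$T(u)=e^\tau\int_0^\infty se^{s^2/2}\,\gamma\{u>\tau+s^2/2\}\,ds\le e^\tau\beta/L^2.$$
If $\mathbb Eq^2\le\varepsilon$, this shows that $T(u)\le o(1)\,\mathbb Eq^2$ as $\varepsilon\to0$. If $\mathbb Eq^2>\varepsilon$, the same conclusion follows from $T(u)\le C\,\mathbb Ew^2=C\varepsilon^2$. Exchanging $u$ and $v$ in the isoperimetric argument, and using $\mathbb Ep^2\le16\varepsilon^2$, gives $T(v)\le o(1)\,\mathbb Ep^2$.

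**Conclusion for functions.** We have $\mathbb E(e^u-e^p)=2T(u)-\mathbb E|e^u-e^p|$ and $\mathbb E(e^v-e^q)\le T(v)$. For small $\varepsilon$, the tails are absorbed by (14), leaving
$$\mathbb Ee^v-1\le-\tfrac1{200}\mathbb Ep^2-\mathbb E|e^u-e^p|+C\varepsilon^3.$$
Pointwise,
$$w^2\le2(e^{p/2}-1)^2+2(e^{u/2}-e^{p/2})^2\le p^2+2|e^u-e^p|.$$
Hence $\mathbb Ee^v\le1-\varepsilon^2/200+C\varepsilon^3$, which proves the functional statement.

**Convex bodies.** Place the Santaló point of $K$ at the origin, so that $K^\circ$ has barycentre zero. Let $f$ be the probability density proportional to $e^{-\|x\|_K^2/2}$. Then $f^\circ$ is proportional to $e^{-\|y\|_{K^\circ}^2/2}$ and has barycentre zero. By Jensen's inequality, $z=0$ attains the infimum in $M(f)$. Thus
$$M(f)=(2\pi)^n\,|K|\,|K^\circ|/|B_2^n|^2.$$
Up to null sets, the nonempty superlevel sets of $f$ are dilates of $K$, and those of any Gaussian density $\Gamma$ are ellipsoids. Since $A(K)\le1$,
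$$\|f-\Gamma\|_{L^1(dx)}=\int_0^\infty\big|\{f>t\}\triangle\{\Gamma>t\}\big|\,dt\ge A(K)\int_0^\infty|\{f>t\}|\,dt=A(K).$$
So $A(K)\le2d(f)$, and the geometric statement follows. ∎
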